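# Hopf Algebras with Triangular Decomposition and Root Data

Claude

*Autonomous unpublished manuscript*

### A Characterization of Quantum Groups for All Parameters and in All Characteristics

**Abstract.** We classify the smooth Hopf algebras with triangular decomposition over a torus whose flag varieties are projective or, equivalently, whose comodules form a highest weight category. They are exactly the multiparameter forms of Lusztig's quantized coordinate algebras of connected reductive groups, and they correspond bijectively to based root data equipped with a family of characters. The characteristic and the parameters are arbitrary, so roots of unity are included. No root system, braiding, growth condition or generation in degree one is assumed. The Weyl group is found as the Galois group of the field of rational functions on the torus over the field of characters.

## 1 Introduction

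### 1.1 Which Hopf Algebras Are Quantum Groups?

Quantum groups are usually defined by generators and relations, with a root system as part of the input. Brown and Goodearl [BG, II.10] ask for axioms that single them out among Hopf algebras. Laugwitz [La] proposed to start from a triangular decomposition. Under a separability hypothesis, he showed that the commutator relations must resemble those of multiparameter quantum groups. Using growth theorems for Nichols algebras, he then characterized $U_q(\mathfrak g)$ for generic positive parameters.

For algebraic groups, the answer is due to Chevalley. A smooth connected affine group is reductive exactly when it has two Borel subgroups meeting in a torus. Here a Borel subgroup is a connected solvable subgroup with projective quotient. Such groups are classified by root data, in every characteristic.

We prove that this description extends to Hopf algebras. The main difficulty is that at roots of unity, or in positive characteristic, the positive part of a quantum group is not generated by primitive elements. The theory of Nichols algebras therefore does not apply.

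### 1.2 Results

A *quantum root datum* $\mathcal D$ is a based root datum $(X,(\alpha_i),(\alpha_i^\vee))$ together with characters $K_i\colon X\to k^\times$ such that

$$K_i(\alpha_j)K_j(\alpha_i)=q_j^{\langle\alpha_i,\alpha_j^\vee\rangle},\qquad\text{where } q_j:=K_j(\alpha_j).\tag{1}$$

To it we attach a multiparameter quantized coordinate algebra $\mathcal O(\mathcal D)$ in Section 6.1. The remaining terms in the next theorem are defined in Section 3. Serre vanishing expresses that the two flag varieties are projective.

**Theorem A.** *Let $H$ be a Hopf algebra with triangular decomposition over an algebraically closed field. The following are equivalent.*

1. *$H$, with its triangular decomposition, is isomorphic to $\mathcal O(\mathcal D)$ for a quantum root datum $\mathcal D$.*
2. *$H$ is smooth and satisfies Serre vanishing.*
3. *$H$ is smooth and quasi-hereditary.*

*The datum $\mathcal D$ is determined by $H$ and its triangular decomposition, and every quantum root datum occurs.*

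The hypotheses enter in stages:

- Section 3 uses only the triangular decomposition. We show that the big cell is a localization of $H$.
- Section 4 adds Serre vanishing or quasi-heredity. We prove a Weyl character formula (Theorem B).
- Section 5 adds smoothness. We recover $\mathcal D$ and show that it determines $H$.

Section 6 constructs $\mathcal O(\mathcal D)$ and discusses special cases.

### 1.3 Notation and Conventions

The field $k$ is algebraically closed, of any characteristic. Antipodes are bijective, and comodules are right comodules. The group $X$ is free abelian of finite rank, and its group algebra $k[X]$ has basis $e^\lambda$. The same symbols are used in $\mathbb Z[X]$ and in its fraction field $\mathbb Q(X)$.

## 2 Background

### 2.1 Earlier Characterizations

Quantum groups at generic parameters in characteristic zero have been characterized among pointed Hopf algebras by growth [Ro, AS, AA] and by complete reducibility [ARS]. The relevant growth theorem for all braidings of diagonal type in characteristic zero is proved in [AG]. Triangular decompositions over other base algebras are studied in [La, Va]. In type $A$ there are also characterizations that take the fusion rules as given [KW, NY2].

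None of these results covers Lusztig's quantum groups at roots of unity or in positive characteristic.

Our notion of triangular decomposition is a graded version of the *dense big cell* of Bichon and Riche [BR], which goes back to [PW]. They classify the simple comodules of such Hopf algebras. In Section 5.3 we adapt two classical ideas: Steinberg's proof of the isomorphism theorem [St], and the Weyl group invariance argument behind the denominator formula [Ka].

### 2.2 Lusztig's Quantum Groups

Fix a based root datum and a parameter $v\in k^\times$ for each simple component. Let $\mathcal O_v$ be the Hopf algebra of matrix coefficients of finite-dimensional $X$-graded modules over Lusztig's divided power algebra [Lu1, Lu2]. In the terminology of Section 3, the following facts are known. We use them only for existence.

- **(L1)** $\mathcal O_v$ has a triangular decomposition. The algebras $N^\pm$ are Lusztig's, generated by the divided powers of the Chevalley generators.
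- **(L2)** For dominant $\lambda$, the induced module $\nabla(\lambda)$ is finite-dimensional and its higher derived functors vanish, for either Borel. Moreover, $\mathcal O_v$ is quasi-hereditary [APW, Wo, RH].
- **(L3)** The graded duals $R^\pm$ of $N^\pm$ are iterated Ore extensions of $k$. This is the integral Levendorskii–Soibelman formula for the dual PBW basis [Ki].

### 2.3 Four Tools

**(F)** Let $R$ be a connected graded Hopf algebra in the category of Yetter–Drinfeld modules over a group. Then $R$ is free, on either side, over each graded Hopf subalgebra. If $R\to\bar R$ is a graded Hopf surjection with coinvariants $R_0$, then $R$ is free over $R_0$, and $R\cong R_0\otimes\bar R$ as graded spaces [Ma].

**(Fa)** Suppose a power series over a unique factorization domain is a rational function. Then its reduced denominator, normalized to have constant term $1$, has coefficients in that domain (Fatou's lemma, see [Ch]).

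**(Bo)** An integer Laurent polynomial of logarithmic Mahler measure zero is, up to sign and a monomial, a product of cyclotomic polynomials evaluated at monomials [Bo].

**(CD)** A nonnegative harmonic function for a symmetric, finitely supported, irreducible random walk on $X$ is constant [CD].

## 3 Triangular Decompositions

### 3.1 Definitions

A Hopf surjection $H\to k[X]$ grades every comodule by *weights*. It also grades $H$ by $X\times X$. If $(v_a)$ is a weight basis of a comodule, the matrix coefficient $t_{ab}$ has bidegree $(\operatorname{wt}v_a,\operatorname{wt}v_b)$.

**Definition 1.** A *triangular decomposition* of $H$ consists of Hopf surjections $\pi^\pm\colon H\to B^\pm$, Hopf surjections $B^\pm\to k[X]$ inducing the same map on $H$, and a homomorphism $\operatorname{ht}\colon X\to\mathbb Z$, subject to three conditions.

- **(T1)** $B^+$ lives in bidegrees $(\mu,\nu)$ with $\operatorname{ht}\mu\ge\operatorname{ht}\nu$, and $B^-$ in those with $\operatorname{ht}\mu\le\operatorname{ht}\nu$. In both, the part with $\operatorname{ht}\mu=\operatorname{ht}\nu$ maps isomorphically onto $k[X]$.
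- **(T2)** Put $R^+_\gamma=B^+_{(0,-\gamma)}$ and $R^-_\gamma=B^-_{(-\gamma,0)}$. The algebras $R^\pm=\bigoplus_\gamma R^\pm_\gamma$ are finite-dimensional in each height.
- **(T3)** The algebra map $\theta=(\pi^-\otimes\pi^+)\Delta\colon H\to B^-\otimes B^+$ is injective.

Thus $B^+=k[X]R^+$ and $B^-=R^-k[X]$ are pointed Hopf algebras. Let $N^\pm$ be the graded dual of $R^\pm$, regarded as a subalgebra of $H^*$ through $u(e^\lambda r)=u(r)$, respectively $u(re^\lambda)=u(r)$. The algebra $N^+$ raises weights and $N^-$ lowers them.

Let $1_\lambda$ denote the projection onto weight $\lambda$. Condition (T3) says that the operators $u^-1_\lambda u^+$ span the image of $H^*$ on each finite-dimensional comodule. It is therefore the dual form of a decomposition $N^-\otimes U^0\otimes N^+$.

Put $a_\lambda=e^\lambda\otimes e^\lambda$. The image of $\theta$ lies in the *big cell*

$$\Omega=\bigoplus_{\lambda\in X}R^-a_\lambda R^+\subset B^-\otimes B^+ .$$

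In $\Omega$, the subalgebras $R^-$ and $R^+$ commute and are normalized by the $a_\lambda$. We identify $H$ with $\theta(H)$ and write $h^\pm=\sum_\gamma\dim R^\pm_\gamma\,e^{-\gamma}$.

The Hopf algebra $H^{\rm cop}$ has a triangular decomposition with $+$ and $-$ exchanged. This is what we mean by *symmetry*.

### 3.2 Highest Weights and the Big Cell

Let

$$\nabla(\lambda)=\operatorname{Ind}_{B^-}^Hk_\lambda=\{h\in H:(\pi^-\otimes\mathrm{id})\Delta h=e^\lambda\otimes h\}.$$

By (T3), $\nabla(\lambda)=H\cap a_\lambda R^+$. The only $N^+$-invariants in $a_\lambda R^+$ are the multiples of $a_\lambda$. Hence

$$X^+:=\{\lambda:\nabla(\lambda)\ne0\}=\{\lambda:a_\lambda\in H\}$$

is a monoid. For $\lambda\in X^+$, the comodule $\nabla(\lambda)$ has simple socle $L(\lambda)=N^-a_\lambda$.

Every simple comodule is of this form, since a weight covector of maximal height embeds it into some $\nabla(\lambda)$. All weights of $\nabla(\lambda)$ other than $\lambda$ have smaller height, and $\lambda$ has multiplicity one.

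Symmetrically, put $\nabla'(\lambda)=H\cap R^-a_\lambda$. When this left comodule is finite-dimensional, its dual is the *Weyl module* $V(\lambda)$, which is generated by a highest weight vector.

**Proposition 2.** *The monoid $X^+$ generates $X$, and $R^+=\bigcup_{\lambda\in X^+}a_\lambda^{-1}\nabla(\lambda)$. The algebra $\Omega$ is the two-sided Ore localization of $H$ at $\{a_\lambda:\lambda\in X^+\}$.*

*Proof.* Let $R_1^+=\bigcup a_\lambda^{-1}\nabla(\lambda)$ and $R_1^-=\bigcup\nabla'(\lambda)a_\lambda^{-1}$. These are directed unions.

If $a_\lambda r\in H$ and $\mu\in X^+$, then $a_\lambda ra_\mu\in H$. So $R_1^+$ is stable under $r\mapsto a_\mu^{-1}ra_\mu$, and by (T2) also under the inverse map. The same holds for $R_1^-$.

Put $\Omega_1=R_1^-k[\mathbb ZX^+]R_1^+$. By (T2), a single $\lambda$ clears the denominators of $R_1^\pm$ up to any given height. Hence each $\omega\in\Omega_1$ satisfies $a_\kappa\omega\in H$ and $\omega a_\kappa\in H$ for some $\kappa\in X^+$.

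We claim that $H\subset\Omega_1$. Let $0\neq h\in H$ have bidegree $(\mu,\mu')$, and write $h=\sum h_\nu$ with $h_\nu\in R^-a_\nu R^+$. Let $n$ be the largest height of a $\nu$ that occurs. We use induction on $n-\operatorname{ht}\mu\ge0$.

The algebra $N^+$ acts on $\theta(h)$ through the second tensor factor, so the weights of $N^+h$ have height at most $n$. By (T3), the same holds for the whole comodule $M$ generated by $h$.

Choose a weight basis $(v_c)$ of $M$, and write $\Delta h=\sum_cv_c\otimes t_c$. If $v_c$ has weight $\nu$ of height $n$, then $v_c\in\nabla'(\nu)$ and $t_c\in\nabla(\nu)$. Therefore $h_\nu\in\Omega_1$ whenever $\operatorname{ht}\nu=n$.

For suitable $\kappa$, the element $a_\kappa(h-\sum_{\operatorname{ht}\nu=n}h_\nu)$ lies in $H$. It is zero or has a smaller induction parameter. This proves the claim.

Projecting onto $B^\pm$ now gives $\mathbb ZX^+=X$ and $R_1^\pm=R^\pm$. Hence $\Omega_1=\Omega$. ∎

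**Lemma 3.** *Suppose $H$ is a Hopf subalgebra of $H'$, and the inclusion $H\subset\Omega$ extends to an algebra embedding $H'\subset\Omega$. Then $H=H'$.*

*Proof.* Let $m$ lie in a finite-dimensional subcoalgebra $C\subset H'$. Choose $a=a_\kappa\in H$ with $aC\subset H$. Then

$$\sum a_{(1)}m\otimes a_{(2)}=\sum\Delta(am_{(1)})\,(1\otimes Sm_{(2)})$$

lies in both $H'\otimes H$ and $H\otimes H'$, hence in $H\otimes H$. Since $\varepsilon(a)=1$, we get $m=\sum S^{-1}(a_{(2)})a_{(1)}m\in H$. ∎

### 3.3 The Axioms

**Definition 4.** Let $H$ have a triangular decomposition.

- $H$ is *smooth* if the trivial $H$-module has finite flat dimension. This holds if $H$ has finite global dimension.
- $H$ satisfies *Serre vanishing* if there is $\lambda_0$ such that, for all $\lambda\in\lambda_0+X^+$, the comodule $\nabla(\lambda)$ is finite-dimensional and $\mathrm R^1\operatorname{Ind}_{B^-}^Hk_\lambda=0$. We require the same of $H^{\rm cop}$.
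- $H$ is *quasi-hereditary* if its comodules form a highest weight category [CPS] in the following sense. All $\nabla(\lambda)$ and $\nabla'(\lambda)$ are finite-dimensional. Only finitely many weights can be reached from a given one by repeatedly passing to composition factors of $\nabla(\cdot)$ and $V(\cdot)$. Finally, $\operatorname{Ext}^n(V(\nu),\nabla(\lambda))=0$ for $n>0$.

Choose $\mu_1,\dots,\mu_r\in X^+$ that generate $X$. Let $\Gamma$ be the monoid they generate, and put $\omega=\sum\mu_j$. We say that a statement holds for *deep* $\lambda$ if it holds on some set $\lambda_0+\Gamma$. This notion is stable under translations and finite conjunctions.

Write $\chi_\lambda=\operatorname{ch}\nabla(\lambda)$. By Proposition 2, $e^{-\lambda}\chi_\lambda$ agrees with $h^+$ down to any prescribed height when $\lambda$ is deep.

**Lemma 5.** *Suppose $H$ satisfies Serre vanishing or is quasi-hereditary. Let $M$ be a finite-dimensional comodule. Then for deep $\lambda$,*

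$$\chi_\lambda\operatorname{ch}M=\sum_\mu\dim M_\mu\;\chi_{\lambda+\mu}.\tag{2}$$

*Proof.* We have $\nabla(\lambda)\otimes M\cong\operatorname{Ind}(k_\lambda\otimes M)$, and $k_\lambda\otimes M$ is filtered by the $k_{\lambda+\mu}$. So Serre vanishing gives (2).

Suppose $H$ is quasi-hereditary. The $V(\nu)$ and the $\nabla(\nu)$ are then dual bases of the Grothendieck group for the Euler form. The coefficient of $\chi_\nu$ in $\chi_\lambda\operatorname{ch}M$ is the Euler pairing of $V(\nu)\otimes M^\vee$ with $\nabla(\lambda)$, where $M^\vee$ is the appropriate dual.

Let $d$ bound $|\operatorname{ht}\mu|$ on the weights of $M$. The pairing vanishes unless $\operatorname{ht}\nu\ge\operatorname{ht}\lambda-d$. So the difference of the two sides of (2) is a combination of $\chi_\nu$ with $\operatorname{ht}\nu\ge\operatorname{ht}\lambda-d$.

For deep $\lambda$, both sides agree with $e^\lambda h^+\operatorname{ch}M$ in these heights. Hence the difference is zero. ∎

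## 4 The Weyl Group

Let $\mathcal R\subset\mathbb Z[X]$ be the ring of characters of finite-dimensional comodules. Let $W\subset GL(X)$ be the group that fixes every element of $\mathcal R$. For a reflection $s\in W$, let $\gamma_s$ be a generator of the cyclic group $(1-s)X$. Let $C^\pm$ be the real cone spanned by the degrees of $R^\pm$.

**Theorem B.** *Suppose $H$ satisfies Serre vanishing or is quasi-hereditary. Then $W$ is finite, the cones $C^\pm$ are polyhedral, and*

$$h^\pm\prod_s(1-e^{-\gamma_s})\in\mathbb Q[X].\tag{3}$$

*For deep $\lambda$ we have the identity of rational functions*

$$\chi_\lambda=\sum_{w\in W}w(e^\lambda h^+).\tag{4}$$

*Proof.* By symmetry it suffices to treat $h=h^+$.

*Step 1: the cone.* By (2), $\chi_{\lambda+\omega}\le\chi_\lambda\operatorname{ch}L(\omega)$ coefficientwise for deep $\lambda$. Fix such a $\lambda$ and iterate. The series $e^{-\lambda-n\omega}\chi_{\lambda+n\omega}$ converge to $h$. So the support of $h$ lies in the monoid generated by the supports of $e^{-\lambda}\chi_\lambda$ and $e^{-\omega}\operatorname{ch}L(\omega)$. These finite sets lie in the support of $h$, so $C^+$ is polyhedral.

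*Step 2: a trace formula.* Let $\mathbb F$ be the fraction field of $\mathcal R$. The leading monomials of the $\operatorname{ch}L(\lambda)$ generate $X$. Hence $\mathbb Q(X)$ is a finite extension of $\mathbb F$, and it equals $\mathbb F\otimes_{\mathcal R}\mathbb Z[X]$.

Consider functions $X\to\mathbb F$, modulo those that vanish for deep weights. Send $e^\mu$ to the class of $\lambda\mapsto\chi_{\lambda+\mu}$. By (2), this map is $\mathcal R$-linear, so it extends $\mathbb F$-linearly to $\mathbb Q(X)$.

Choose an $\mathbb F$-basis $e^{\lambda_1}=1,\dots,e^{\lambda_n}$ of $\mathbb Q(X)$. The linear relations expressing the $e^{\mu_j+\lambda_a}$ in this basis then hold among the corresponding translates of $\chi$, on some set $\lambda_0+\Gamma$. Define an $\mathbb F$-linear functional by $e^{\lambda_0+\lambda_a}\mapsto\chi_{\lambda_0+\lambda_a}$. By induction over $\Gamma$, it sends $e^\lambda$ to $\chi_\lambda$ for all $\lambda\in\lambda_0+\Gamma$. Thus there is $c\in\mathbb Q(X)$ with

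$$\chi_\lambda=\operatorname{Tr}_{\mathbb Q(X)/\mathbb F}(ce^\lambda)\qquad(\lambda\in\lambda_0+\Gamma).$$

We may assume $\lambda_0\in X^+$.

*Step 3: growth.* Put $d(\lambda)=\dim\nabla(\lambda)$ and $M=\bigoplus_j\big(L(\mu_j)\oplus L(\mu_j)^*\big)$. By (2), $d$ is harmonic at deep weights for the symmetric random walk given by the weights of $M$. In particular, $d(\lambda\pm\mu_j)\le\dim M\cdot d(\lambda)$.

Fix $\mu\in\omega+\Gamma$ and consider the functions

$$\nu\mapsto d(\lambda_0+n\mu+\nu)/d(\lambda_0+n\mu).$$

On each finite set they are bounded and harmonic for large $n$. By (CD), every limit point is the constant $1$. Hence $d(\lambda_0+n\mu)$ grows subexponentially in $n$.

*Step 4: the Galois group.* Let $p(T)$ be the minimal polynomial of $e^\mu$ over $\mathbb F$. The nonzero sequence $(\chi_{\lambda_0+n\mu})_n$ satisfies the linear recurrence given by the irreducible polynomial $p$. So the reduced denominator of $\sum_n\chi_{\lambda_0+n\mu}T^n$ is the reversal of $p$. By (Fa), $p\in\mathbb Z[X][T]$.

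Evaluate at a point of the compact torus $\operatorname{Hom}(X,S^1)$. By Step 3, the series converges for $|T|<1$. Outside the zero set of a resultant the fraction remains reduced, so all roots of $p$ lie in the closed unit disc. By Jensen's formula, $p$ has Mahler measure zero. By (Bo), every root of $p$ has the form $\zeta e^\nu$, with $\zeta$ a root of unity and $\nu\in X\otimes\mathbb Q$.

The weights in $\omega+\Gamma$ generate $X$. So every $\mathbb F$-embedding of $\mathbb Q(X)$ into an algebraic closure has the form $e^\lambda\mapsto\zeta(\lambda)e^{w\lambda}$, for homomorphisms $\zeta$ and $w$.

Such an embedding fixes $\operatorname{ch}M$. Setting all monomials equal to $1$ gives $\sum_\lambda\dim M_\lambda\,\zeta(\lambda)=\dim M$. Hence $\zeta=1$, and $w$ permutes the weights of $M$, so $w\in W$. Therefore $\mathbb Q(X)/\mathbb F$ is Galois with group $W$.

*Step 5: the value of $c$.* Choose $\mu\in\omega+\Gamma$ with trivial stabilizer in $W$. For $w\ne1$, the weight $w\mu$ occurs in $L(\mu)$, so $\operatorname{ht}w\mu<\operatorname{ht}\mu$.

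Take $\lambda=\lambda_0+n\mu$ in the identity $e^{-\lambda}\chi_\lambda=e^{-\lambda}\sum_ww(ce^\lambda)$, and let $n\to\infty$. In the completion of $\mathbb Q(X)$ with respect to height, the left side tends to $h$ and the right side to $c$. This proves (4).

*Step 6: poles.* The polynomial $\prod_w(T-e^{w\mu_j})$ has invertible constant term, so $e^{-\mu_j}\in\mathbb Q[X]^W[e^{\mu_j}]$. Hence the deep monomials span $\mathbb Q[X]$ over $\mathbb Q[X]^W$. It follows that $\operatorname{Tr}(h\,\mathbb Q[X])\subset\mathbb Q[X]^W$, that is, $h$ lies in the inverse different.

In codimension one, $\mathbb Q[X]$ ramifies over $\mathbb Q[X]^W$ only along the fixed loci $e^{\gamma_s}=1$ of reflections. The ramification there is tame of index two. This gives (3). ∎

## 5 Classification in the Smooth Case

In this section, $H$ satisfies condition 2 or condition 3 of Theorem A.

### 5.1 Recovering a Root System

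The algebra $\Omega$ is flat over $H$, satisfies $\Omega\otimes_Hk=k$, and is free over $R^\pm$. So $k$ has finite flat dimension over $R^\pm$, and over every subalgebra over which $R^\pm$ is free. We will use the following consequence:

$(\ast)$ *If $R^\pm$ is free over a finite-dimensional graded subalgebra, then that subalgebra is $k$.*

**Proposition 6.** *The group $W$ is generated by reflections $s_i$, and $C^+=C^-$ is spanned by a corresponding system of simple roots. The part $R_i^\pm$ of $R^\pm$ on the $i$-th extremal ray is a polynomial ring:*

$$R_i^+=k[x_i],\qquad R_i^-=k[y_i].$$

*The degrees $\alpha_i^\pm$ of the generators each equal one or two times the primitive lattice vector on that ray, and $(1-s_i)X\subset\mathbb Z\alpha_i^\pm$. For deep $\lambda$, write $\lambda-s_i\lambda=m\alpha_i^+$. Then the part of $\nabla(\lambda)$ with weights on $\lambda+\mathbb R\alpha_i^+$ has basis $a_\lambda x_i^n$, $0\le n\le m$.*

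*Proof.* Index the extremal rays of $C^+$ by $i$. A ray is a face, so $R_i^+$ is both a Hopf subalgebra and a quotient of $R^+$. Let $\alpha_0$ be the primitive lattice vector on the ray, put $t=e^{-\alpha_0}$, and let $h_i(t)$ be the Hilbert series of $R_i^+$.

Choose a generic linear form $\eta$ that vanishes on the ray and is positive on the rest of $C^+$. Take $\eta$-leading terms in (3). At most one reflection of $W$ has its root on the ray, and for such a reflection $\pm\gamma_s\in\{\alpha_0,2\alpha_0\}$. Hence $(1-t^2)h_i$ is a polynomial. If there is no such reflection, $h_i$ itself is a polynomial.

In the lowest positive degree of $R_i^+$, choose a common eigenvector $x_i$ for conjugation by $X$. It is primitive, so it generates a Hopf subalgebra. By (F) and $(\ast)$, it is not nilpotent. So $h_i$ is not a polynomial, and the reflection $s_i$ exists.

The coefficients of $h_i$ are bounded, so $R_i^+$ is free of finite rank over $k[x_i]$ and is noetherian. Since $k$ has finite flat dimension over $R_i^+$, the series $1/h_i$ is a polynomial. It divides $1-t^2$ and vanishes at $t=1$. Thus $h_i$ is $1/(1-t)$ or $1/(1-t^2)$, and $R_i^+=k[x_i]$.

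Now let $\lambda\in X^+$ have trivial stabilizer. The orbit $W\lambda$ consists of weights of $L(\lambda)$, so it lies in $\lambda-C^+$. It contains the point $s_i\lambda$ on each extremal ray of this cone. The orbit lies on a sphere, so the edges of its convex hull at $\lambda$ are exactly the segments $[\lambda,s_i\lambda]$.

The edge graph of a polytope is connected. Therefore the $s_i$ generate $W$. For a finite reflection group, the edges at a regular point of an orbit polytope point along the simple roots. This identifies $C^+$, and the same argument gives $C^-=C^+$.

For deep $\lambda$, only $w=1$ and $w=s_i$ contribute to the $\eta$-leading term of (4). Writing $\alpha=\alpha_i^+$, this term is

$$\frac{e^\lambda-e^{s_i\lambda-\alpha}}{1-e^{-\alpha}}.$$

It is a Laurent polynomial. This gives $\lambda-s_i\lambda\in\mathbb Z\alpha$, first for deep $\lambda$ and hence for all $\lambda$. It also gives the last assertion. The statements for $R^-$ follow by symmetry. ∎

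### 5.2 The Commutator Relations

Put $B_i^+=k[X]k[x_i]$ and $B_i^-=k[y_i]k[X]$. These are Hopf quotients of $B^\pm$. Define characters $K_i,K_i'$ of $X$ by

$$x_ie^\lambda=K_i(\lambda)e^\lambda x_i,\qquad e^\lambda y_i=K_i'(\lambda)y_ie^\lambda .$$

Let $E_i^{(n)}\in N^+$ and $F_i^{(n)}\in N^-$ be dual to $x_i^n$ and $y_i^n$. Then

$$\Delta E_i^{(n)}=\sum_{a+b=n}E_i^{(a)}\otimes K_i^aE_i^{(b)},\qquad \Delta F_i^{(n)}=\sum_{a+b=n}F_i^{(a)}K_i'^{\,b}\otimes F_i^{(b)}.\tag{5}$$

The map $(\pi^+\otimes\pi^-)\Delta$ sends $H$ into the algebra

$$\bigoplus_{\mu,\mu'}\prod_\nu B^+_{(\mu,\nu)}\otimes B^-_{(\nu,\mu')}.$$

It sends $a_\lambda$ to $e^\lambda\otimes e^\lambda$ plus terms with $\nu$ of lower height, and this element is invertible. By Proposition 2, the map extends to $\Omega$. The extension preserves bidegrees, and applying a counit to one factor recovers the projections $\Omega\to B^\pm$.

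Let $\vartheta_{ij}$ be this extension followed by the projections onto $B_i^+$ and $B_j^-$. The simple roots are linearly independent. So, for reasons of bidegree, $\vartheta_{ij}$ kills the components of $R^+$ off the $i$-th ray and those of $R^-$ off the $j$-th ray. Thus $\vartheta_{ij}$ factors through $k[y_j]\,k[X]\,k[x_i]$.

Let $\mathbf t_i^\pm$ be the matrices of the $B_i^\pm$-coactions on a comodule. By construction,

$$\vartheta_{ij}(\mathbf t_j^-\otimes\mathbf t_i^+)=\mathbf t_i^+\otimes\mathbf t_j^-,\tag{6}$$

where the matrices are multiplied and their entries are tensored. Comparing coefficients, (6) is a system of straightening rules

$$E_i^{(n)}F_j^{(m)}=F_j^{(m)}E_i^{(n)}\quad(i\ne j),\qquad E_i^{(n)}F_i^{(m)}=\sum_{r\ge0}F_i^{(m-r)}g_{i,n,m,r}E_i^{(n-r)},$$

where the $g_{i,n,m,r}$ are functions of the weight.

**Proposition 7.** *We have $\alpha_i^+=\alpha_i^-=:\alpha_i$ and $K_i'=K_i\circ s_i$. Define $\alpha_i^\vee$ by $s_i\lambda=\lambda-\langle\lambda,\alpha_i^\vee\rangle\alpha_i$. Then $\mathcal D=(X,\alpha_i,\alpha_i^\vee,K_i)$ is a quantum root datum. After rescaling the $y_i$, the maps $\vartheta_{ij}$ depend only on $\mathcal D$. With $z=x_i\otimes y_i$ and $m=\langle\lambda,\alpha_i^\vee\rangle$,*

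$$\vartheta_{ii}(a_\lambda)=(e^\lambda\otimes e^\lambda)\prod_{n=0}^{m-1}(1+q_i^nz).\tag{7}$$

*For $m<0$, the product means $\prod_{n=m}^{-1}(1+q_i^nz)^{-1}$.*

*Proof.* Fix $i$ and drop it from the notation. By symmetry we may assume $\alpha^-\in\{\alpha^+,2\alpha^+\}$. Write $\alpha=\alpha^+$ and $\tilde x=x\otimes e^{-\alpha}$.

Take $\lambda$ deep, and let $w_n=a_\lambda x^n$, $0\le n\le m$, be the basis from Proposition 6. For reasons of weight:

- $F^{(r)}w_m=0$ for $r\ge1$;
- $F^{(r)}w_{m-1}=0$ for $r\ge2$;
- $F^{(1)}w_{m-1}=fw_m$ for a scalar $f$, where $f=0$ if $\alpha^-\ne\alpha$.

Hence, for a nonzero multiple $c$ of $f$ (or $c=0$ if $f=0$),

$$\vartheta(w_m)=(e^\lambda\otimes e^\lambda)\,\tilde x^m,\qquad\vartheta(w_{m-1})=(e^\lambda\otimes e^\lambda)\,\tilde x^{m-1}(1+cz).$$

The target of $\vartheta$ has no zero divisors, and $w_m=w_{m-1}x$. So $\vartheta(x)=(1+cz)^{-1}\tilde x$. In particular, $c$ does not depend on $\lambda$.

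Suppose $c=0$. Then $w_m=a_\lambda x^m$ gives $\vartheta(a_\lambda)=e^\lambda\otimes e^\lambda$. This means that $F^{(r)}a_\lambda=0$ for all $r\ge1$. That is impossible, because $L(\lambda)=N^-a_\lambda$ has the weight $s\lambda\ne\lambda$. Hence $\alpha^-=\alpha$, and we rescale $y$ so that $c=1$.

Put $p=K'(\alpha)^{-1}$, so that $\tilde xz=pz\tilde x$. From $w_m=a_\lambda x^m$ we obtain (7) for deep $\lambda$, with $p$ in place of $q$. Now apply $\vartheta$ to $xa_\lambda=K(\lambda)a_\lambda x$. After cancellation, this gives

$$1+p^mz=1+K(\lambda)K'(\lambda)^{-1}z .$$

Thus $K(\lambda)=K'(s\lambda)$ for deep $\lambda$, and hence for all $\lambda$. In particular, $p=K(\alpha)=q$. Formula (7) extends to all $\lambda$ by multiplicativity.

It remains to determine $\vartheta(y)$. By bidegree, it equals $(e^{-\alpha}\otimes y)g(z)$ for a power series $g$ with $g(0)=1$. The $B_i^\pm$-coactions on the span of the $w_n$ are determined by $\mathcal D$, since we know $\Delta x$, $\vartheta(x)$ and $\vartheta(a_\lambda)$.

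Consider the $(m,m-1)$ entry of (6) for these coactions. The argument of $\vartheta$ is

$$\sum_{r\ge0}c_r\,y^{r+1}a_{s\lambda+(r+1)\alpha}x^r,\qquad c_0=f\ne0 .$$

Comparing powers of $z$ determines the coefficients of $g$ recursively.

Finally, let $i\ne j$. By bidegree,

$$\vartheta_{ij}(x_i)=x_i\otimes e^{-\alpha_i},\qquad\vartheta_{ij}(y_j)=e^{-\alpha_j}\otimes y_j,\qquad\vartheta_{ij}(a_\lambda)=e^\lambda\otimes e^\lambda.$$

Since $x_i$ and $y_j$ commute in $\Omega$, we get $K_i(\alpha_j)K_j'(\alpha_i)=1$. With $K_j'=K_j\circ s_j$, this is (1). The integers $\langle\alpha_i,\alpha_j^\vee\rangle$ form a Cartan matrix of finite type by Proposition 6. ∎

### 5.3 The Isomorphism Theorem

Let $\mathcal C(\mathcal D)$ be the category of finite-dimensional $X$-graded spaces with compatible $B_i^\pm$-coactions, for all $i$, that satisfy (6). It depends only on $\mathcal D$, and every finite-dimensional $H$-comodule gives an object of it.

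This category is closed under subquotients. It is closed under tensor products because $\vartheta_{ij}$ is multiplicative. It is closed under duals because dualizing replaces the matrices $\mathbf t_j^-\otimes\mathbf t_i^+$ and $\mathbf t_i^+\otimes\mathbf t_j^-$ by their inverses, up to transposition. So $\mathcal C(\mathcal D)$ is the category of finite-dimensional comodules of a Hopf algebra $H_{\mathcal D}$, and there is a Hopf map $H\to H_{\mathcal D}$.

**Lemma 8.** *Fix $i$. A finite-dimensional graded space with $B_i^\pm$-coactions satisfying (6) for $j=i$ has $s_i$-invariant character.*

*Proof.* We may assume the space is simple. By straightening, it is spanned by the vectors $F_i^{(r)}v$, where $v$ is a highest weight vector of some weight $\lambda$.

By simplicity, $F_i^{(r)}v\ne0$ exactly when $E_i^{(r)}F_i^{(r)}v\ne0$. This holds exactly when $z^r$ occurs in (7). If $m<0$, infinitely many powers occur, which is impossible. If $m\ge0$, the set of exponents that occur is invariant under $r\mapsto m-r$. ∎

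Let $\Phi^+$ be the set of positive roots, and put $D=\prod_{\beta\in\Phi^+}(1-e^{-\beta})$.

**Lemma 9.** *Let $\mathcal A$ be either the category of finite-dimensional $H$-comodules or $\mathcal C(\mathcal D)$. The algebra $N^-_{\mathcal A}$ of operators on $\mathcal A$ generated by the $F_i^{(n)}$ has Hilbert series $1/D$. The same holds for the algebra $N^+_{\mathcal A}$ generated by the $E_i^{(n)}$.*

*Proof.* Let $\widehat X=\operatorname{Hom}(X,k^\times)$. By (5), $U=N^-_{\mathcal A}\cdot k\widehat X$ is a Hopf algebra graded by the root lattice.

Fix $i$. Then $U$ projects onto its Hopf subalgebra $U_i$ generated by $\widehat X$ and the $F_i^{(n)}$. Let $Z$ be the algebra of right coinvariants of this projection. Then $U\cong Z\otimes U_i$, and $Z$ is stable under the adjoint action of $U_i$.

By (5), $Z$ contains $F_j^{(m)}$ for $j\ne i$. The subalgebra generated by the spaces $\operatorname{ad}(U_i)F_j^{(m)}$, multiplied by $U_i$, is a subalgebra containing all generators of $U$. So these spaces generate $Z$.

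For $M\in\mathcal A$, the adjoint action makes $\operatorname{End}M=M\otimes M^*$ an object of $\mathcal A$. The operator $F_j^{(m)}$ commutes with all $E_i^{(n)}$. By (5), it is therefore killed by $\operatorname{ad}E_i^{(n)}$ for $n>0$.

By straightening, the span of the $\operatorname{ad}(F_i^{(r)})F_j^{(m)}$ is also stable under the $\operatorname{ad}E_i^{(n)}$. By Lemma 8, these elements vanish for $r>-m\langle\alpha_j,\alpha_i^\vee\rangle$, independently of $M$.

It follows that $Z$ is stable under all $\operatorname{ad}E_i^{(n)}$ and $\operatorname{ad}F_i^{(n)}$, and that each coset of $\mathbb Z\alpha_i$ supports a finite-dimensional part of $Z$. Each such part embeds into some $\operatorname{End}M$. By Lemma 8, $\operatorname{ch}Z$ is $s_i$-invariant.

Consequently

$$D\cdot\operatorname{ch}N^-_{\mathcal A}=\frac{D}{1-e^{-\alpha_i}}\cdot\operatorname{ch}Z$$

is $s_i$-invariant for every $i$. A $W$-invariant series supported in the negative root cone is constant, and here the constant term is $1$. The argument for $N^+_{\mathcal A}$ is symmetric. ∎

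**Theorem 10.** *The map $H\to H_{\mathcal D}$ is an isomorphism. It identifies $N^+$ and $N^-$ with the algebras generated by the $E_i^{(n)}$ and the $F_i^{(n)}$ on $\mathcal C(\mathcal D)$.*

*Proof.* Let $\bar N^+\subset N^+$ be the subalgebra generated by the $E_i^{(n)}$. By (5), its graded dual is a Hopf quotient $\bar R$ of $R^+$. By (F) and Lemma 9, the algebra $R_0$ of coinvariants has Hilbert series $h^+D$.

For the reflection $s$ in a root $\beta$, we have $\pm\gamma_s\in\{\beta,2\beta\}$. By (3), the denominator of $h^+D$ divides $\prod_\beta(1+e^{-\beta})$.

Substitute $e^{-\gamma}\mapsto t^{\operatorname{ht}\gamma}$. We obtain a series with nonnegative coefficients whose poles lie on the unit circle and differ from $1$. By Pringsheim's theorem it has no poles, so it is a polynomial. Thus $R_0$ is finite-dimensional, and $R_0=k$ by $(\ast)$. Hence $\bar N^+=N^+$. By symmetry, the $F_i^{(n)}$ generate $N^-$.

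By Lemma 9, the surjections $N^\pm_{\mathcal C(\mathcal D)}\to N^\pm$ are therefore isomorphisms. So every object of $\mathcal C(\mathcal D)$ is a $B^\pm$-comodule, compatibly with tensor products by (5). This gives Hopf maps $H_{\mathcal D}\to B^\pm$ that extend $\pi^\pm$.

By straightening, the products $u^-1_\lambda u^+$ span all operators generated by the $E_i^{(n)}$, $F_i^{(n)}$ and $1_\lambda$. So the resulting map $H_{\mathcal D}\to\Omega$ is injective. Thus $H\subset H_{\mathcal D}\subset\Omega$, and Lemma 3 applies. ∎

## 6 Classes of Quantum Groups

### 6.1 Existence

Let $\mathcal D$ be a quantum root datum. By (1), $q_i^{\langle\alpha_j,\alpha_i^\vee\rangle}=q_j^{\langle\alpha_i,\alpha_j^\vee\rangle}$. So on each simple component we have $q_i=v^{2d_i}$ for some $v\in k^\times$, where $d_i\in\{1,2,3\}$ is the usual symmetrizer.

Let $I$ index the simple roots, and let $\mathrm{pr}\colon\tilde X=X\oplus\mathbb Z^I\to X$ be the projection. Define a root datum on $\tilde X$ with roots $\tilde\alpha_i=(\alpha_i,\epsilon_i)$ and coroots $\alpha_i^\vee\circ\mathrm{pr}$. Replacing $v$ by $v^{-1}$ if the coproduct convention requires it, Lusztig's algebra $\mathcal O_v$ for this datum has characters

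$$K_i^0(\lambda)=v^{d_i\langle\lambda,\alpha_i^\vee\rangle}.$$

The ratios $\psi_i=(K_i\circ\mathrm{pr})/K_i^0$ satisfy $\psi_i(\tilde\alpha_i)=1$ and $\psi_i(\tilde\alpha_j)\psi_j(\tilde\alpha_i)=1$. The $\tilde\alpha_i$ are part of a basis of $\tilde X$. So there is a bicharacter $\sigma$ of $\tilde X$ with

$$\sigma(\tilde\alpha_i,\lambda)/\sigma(\lambda,\tilde\alpha_i)=\psi_i(\lambda).$$

Twist the product of $\mathcal O_v$ by $\sigma$. That is, multiply the product of elements of bidegrees $(\mu,\nu)$ and $(\mu',\nu')$ by $\sigma(\mu,\mu')/\sigma(\nu,\nu')$. The resulting Hopf algebra $\tilde{\mathcal O}$ has characters $K_i\circ\mathrm{pr}$, and it still satisfies (L1)–(L3).

For $\epsilon\in\ker\mathrm{pr}$, the element $a_\epsilon$ is grouplike. Conjugation by it fixes the generators $E_i^{(n)}$ and $F_i^{(n)}$ of $N^\pm$, so it is central. Define

$$\mathcal O(\mathcal D)=\tilde{\mathcal O}/(a_\epsilon-1:\epsilon\in\ker\mathrm{pr}).$$

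The coalgebra $\tilde{\mathcal O}$ and its Borel quotients are direct sums indexed by the cosets of the root lattice in $\tilde X$. The $a_\epsilon$ permute these summands freely. So the quotient retains one summand from each orbit and leaves $R^\pm$ unchanged. Hence $\mathcal O(\mathcal D)$ has a triangular decomposition, satisfies Serre vanishing, and is quasi-hereditary.

By (L3), its big cell $\Omega$ has finite global dimension. For any right module $N$, we have

$$\operatorname{Tor}^{\mathcal O(\mathcal D)}(N,k)=\operatorname{Tor}^\Omega(N\otimes_{\mathcal O(\mathcal D)}\Omega,k).$$

So $\mathcal O(\mathcal D)$ is smooth. By construction, its quantum root datum is $\mathcal D$.

*Proof of Theorem A.* We have just shown that 1 implies 2 and 3, and that every datum occurs. Suppose $H$ satisfies 2 or 3. Proposition 7 attaches a datum $\mathcal D$ to $H$, and Theorem 10 gives $H\cong H_{\mathcal D}\cong\mathcal O(\mathcal D)$, compatibly with the triangular decompositions. The datum is unique because it is read off from $B^\pm$ and the characters of comodules. ∎

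### 6.2 Special Cases

**Corollary 11.** *Every smooth cosemisimple Hopf algebra with triangular decomposition is isomorphic to some $\mathcal O(\mathcal D)$.*

*Proof.* Cosemisimplicity gives $\nabla(\lambda)=L(\lambda)=V(\lambda)$, and all higher Ext groups vanish. So $H$ is quasi-hereditary. ∎

When $q_i\ne1$, the linear term of (7) gives

$$E_i^{(1)}F_j^{(1)}-F_j^{(1)}E_i^{(1)}=\delta_{ij}\,\frac{K_i-K_i'}{q_i-1}.$$

These are the commutator relations found in [La]. Here they are obtained without a separability hypothesis, and the Lie algebra is recovered from the root datum without passing to a limit.

If all $K_i$ are trivial, then $\mathcal O(\mathcal D)$ is the coordinate algebra of the connected reductive group with the given root datum. Multiplying the standard $K_i$ by characters that are trivial on the root lattice gives the twisted quantum groups of [KW, NY1].

Neither hypothesis in condition 2 of Theorem A can be omitted:

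- The group $SL_2\ltimes k^2$ is smooth and has a triangular decomposition, but it is not reductive.
- In positive characteristic, let $G$ be a semisimple group with Frobenius kernel $G_1$ and maximal torus $T$. The group scheme $G_1T$ has a triangular decomposition and satisfies Serre vanishing, but it is not smooth. Theorem B still applies to it.

### 6.3 Other Contexts

The triangular decomposition is a hypothesis of Theorem A, and we make no claim about deformations of reductive groups that lack one. Two further cases are not treated here. The first is the classification of the non-smooth Hopf algebras covered by Theorem B. The second is the case of non-abelian weight groups, which occur for the free quantum groups of [BR].

## References

[AA] N. Andruskiewitsch, I. Angiono, On Nichols algebras with generic braiding, in *Modules and Comodules*, Birkhäuser, 2008.

[AG] I. Angiono, A. García Iglesias, Finite GK-dimensional Nichols algebras of diagonal type and finite root systems, *Indiana Univ. Math. J.*

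[APW] H. H. Andersen, P. Polo, K. Wen, Representations of quantum algebras, *Invent. Math.* 104 (1991).

[ARS] N. Andruskiewitsch, D. Radford, H.-J. Schneider, Complete reducibility theorems for modules over pointed Hopf algebras, *J. Algebra* 324 (2010).

[AS] N. Andruskiewitsch, H.-J. Schneider, A characterization of quantum groups, *J. Reine Angew. Math.* 577 (2004).

[BG] K. A. Brown, K. R. Goodearl, *Lectures on Algebraic Quantum Groups*, Birkhäuser, 2002.

[Bo] D. W. Boyd, Kronecker's theorem and Lehmer's problem for polynomials in several variables, *J. Number Theory* 13 (1981).

[BR] J. Bichon, S. Riche, Hopf algebras having a dense big cell, *Trans. Amer. Math. Soc.* 368 (2016).

[CD] G. Choquet, J. Deny, Sur l'équation de convolution $\mu=\mu*\sigma$, *C. R. Acad. Sci. Paris* 250 (1960).

[Ch] J.-L. Chabert, Anneaux de Fatou, *Enseign. Math.* 18 (1972).

[CPS] E. Cline, B. Parshall, L. Scott, Finite-dimensional algebras and highest weight categories, *J. Reine Angew. Math.* 391 (1988).

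[Ka] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge Univ. Press, 1990.

[Ki] Y. Kimura, Quantum unipotent subgroup and dual canonical basis, *Kyoto J. Math.* 52 (2012).

[KW] D. Kazhdan, H. Wenzl, Reconstructing monoidal categories, *Adv. Soviet Math.* 16 (1993).

[La] R. Laugwitz, Pointed Hopf algebras with triangular decomposition, arXiv:1504.06456.

[Lu1] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[Lu2] G. Lusztig, Study of a $\mathbf Z$-form of the coordinate ring of a reductive group, *J. Amer. Math. Soc.* 22 (2009).

[Ma] A. Masuoka, On Hopf algebras with cocommutative coradicals, *J. Algebra* 144 (1991).

[NY1] S. Neshveyev, M. Yamashita, Twisting the $q$-deformations of compact semisimple Lie groups, *J. Math. Soc. Japan* 67 (2015).

[NY2] S. Neshveyev, M. Yamashita, Classification of non-Kac compact quantum groups of $SU(n)$ type, arXiv:1405.6574.

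[PW] B. Parshall, J. Wang, Quantum linear groups, *Mem. Amer. Math. Soc.* 89 (1991).

[RH] S. Ryom-Hansen, A $q$-analogue of Kempf's vanishing theorem, *Mosc. Math. J.* 3 (2003).

[Ro] M. Rosso, Quantum groups and quantum shuffles, *Invent. Math.* 133 (1998).

[St] R. Steinberg, The isomorphism and isogeny theorems for reductive algebraic groups, *J. Algebra* 216 (1999).

[Va] C. Vay, On Hopf algebras with triangular decomposition, arXiv:1808.03799.

[Wo] D. Woodcock, Schur algebras and global bases: new proofs of old vanishing theorems, *J. Algebra* 191 (1997).
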